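\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\edvo{\rule{6pt}{6pt}}

\begin{document}

\title[]{On finite presentability of relatively free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely presented relatively free group which is neither free nor virtually nilpotent is constructed. This gives a negative answer to Problem 11.73 of the Kourovka Notebook.
\end{abstract}

\maketitle

{\bf 1. Introduction.} Let $F$ be a free group of finite rank and $R$ a non-trivial verbal (that is, fully invariant) subgroup of $F$. When is the relatively free group $F/R$ finitely presented? Equivalently, when do all instances of a system of laws follow from finitely many of them?

This happens if $F/R$ is virtually nilpotent. The other known results are negative. Extending a theorem of A.L.~Shmelkin \cite{shm}, O.V.~Kulikova and A.Yu.~Olshanskii \cite{ko} proved that $F/[M,N]$ is not finitely presented if $M,N$ are non-trivial normal subgroups and $MN$ has infinite index. By a theorem of R.~Bieri and R.~Strebel \cite{bs}, a non-cyclic group $F/R$ is not finitely presented if its variety contains some $\mathbb Z_p\wr\mathbb Z$. Nor are the non-cyclic free Burnside groups of large odd exponent finitely presented \cite[\S19]{book}.

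Olshanskii asked whether every finitely presented relatively free group of a proper variety is virtually nilpotent \cite[Problem 11.73]{kour}. The question was recently recorded as open in \cite{ars}. We show that the answer is negative.

{\bf Theorem 1.} {\it The free group $F=F(a,b)$ has a finite subset whose normal closure $R$ is fully invariant, and such that $G=F/R$ is non-abelian and $G/Z(G)$ is perfect.}

{\bf Corollary 1.} {\it There is a non-abelian variety whose free group of rank two is finitely presented, and in which all finite groups and all solvable groups are abelian. This relatively free group is neither free nor virtually nilpotent.}

The closest earlier constructions are the following. Olshanskii \cite{fin} found a non-abelian variety whose finite groups are abelian. Olshanskii and M.V.~Sapir \cite{os} found a finitely presented non-amenable group satisfying a law. An infinite finitely presented periodic group was recently constructed in \cite{oa}. None of these constructions gives a finitely presented relatively free group.

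The proof has two parts. In 2.2 we write down a finite set of relations which implies its own images under nine substitutions. The idea comes from the self-simulating tilings of \cite{drs}, and the way in which our diagrams share cells resembles Laakso's spaces \cite{laa}. In 2.3--2.7 we show that these relations do not force commutativity. Our use of periodic words there, including the induction in Lemma 6, follows \cite{fin} and \cite[\S18]{book}. The usual induction on the rank of relators is not available, since the shortest relations already imply the law. We use induction on a weighted area instead. The outside results needed for Theorem 1 are the basic facts on A-maps \cite{book} and the existence of retra-products \cite{six}.

\medskip
{\bf 2. Proofs.}

{\bf 2.1. Parameters.} Put $\tau=10^{-6}$, $D=10/\tau$, $\theta=1/(1000D)$. Let $\beta\gg\gamma\gg\varepsilon\gg\iota$ be the parameters of \cite[\S15]{book}, chosen with $\beta\ll\theta$, and put $\eta=\varepsilon/(10D)$. Then choose integers
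$$N\ll N_1\ll M\ll K,\qquad g_1=K^{30},\qquad g_2=g_1^3\ll R_0 .$$
After them we choose a large disc $B$, then a finite group $\Gamma$, and last of all a large integer $n$. The letter $C$ denotes various constants which depend only on the parameters preceding $K$. In an argument requiring $N$, $N_1$ or $M$ to be large, $C$ does not depend on that parameter.

\medskip
{\bf 2.2. Relations which reproduce themselves.} Let $F_5$ be free on $u,v,y,z,A$. We consider a set $\Phi$ of nine endomorphisms, called {\it moves}. Eight moves multiply one of $y,z$ on the right by one of $u^{\pm1},v^{\pm1}$, square $A$, and fix the other generators. The ninth sends $u,v,y,z,A$ to $y,z,1,1,y^Nz^N$.

{\it Code words.} Put $h=\lfloor\sqrt n\rfloor$ and
$$(T_1,\dots,T_7)=(u,\ u,\ uA^{N_1}v,\ u,\ uA^{N_1}y,\ u,\ uA^{N_1}z).$$
A {\it name} consists of six {\it entries}, each a string of 17 digits from $\{1,\dots,h\}$. For a name $x$ and $1\le i\le4M$, let $\sigma_1,\dots,\sigma_{103}$ be $i$ followed by the digits of $x$. Let $(\epsilon_j)$ be the sequence $0,0,1$ followed by the pairs $4kh+\sigma_k,\ (4k+3)h-\sigma_k$ for $k=1,\dots,103$. It increases strictly from the second term on, and its sum does not depend on $x,i$. The $i$-th {\it block} is
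$$\prod_j\prod_{k=1}^7A^{\pm(n+\epsilon_j)}T_k^{\pm1},$$
with minus signs for $M<i\le3M$ and plus signs otherwise. Its factors $A^{\pm e}T_k^{\pm1}$ are called {\it syllables}. The {\it code word} $w_x$ is the product of the $4M$ blocks. It lies in $[F_5,F_5]$ and has at most $C$ syllables, each depending on at most one entry of $x$.

{\it The dictionary.} Put $L=2N$. Let $\mathcal D$ consist of the words of length at most 1 and of all subwords of length at most $n/(R_0L^k)$ of the words $\psi(S)^{\pm1}$. Here $S$ is a syllable, $\psi$ is a product of $k\ge0$ moves, and no cancellations are made. Only $k\le\log_Ln$ matter, so $|\mathcal D|\le n^7$. A syllable is a product of at most $3R_0$ words from $\mathcal D$. For $d\in\mathcal D$ and $\varphi\in\Phi$, the word $\varphi(d)$ is a product of at most $2L^2$ such words.

{\it Sheets.} Let $B$ be a large regular hexagon in the triangular lattice. The distance between two vertices along $\partial B$ is at most three times their distance in $B$. Orient the edges, the boundary ones along $\partial B$. We shall choose pairwise non-adjacent {\it special} vertices $c_1,\dots,c_J$ in this order on $\partial B$, and numbers $j(c_i)\in\{1,2,3,4\}$. For the other vertices put $j(c)=1$. Let $H$ be a cyclic group on the set of pairs $(\varphi,c)$, where $\varphi\in\Phi$ and $c$ is a vertex of $B$ or the symbol $*$.

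Let $\Gamma$ be the $g_2$-retra-product of copies $\Gamma_c$ of $H$, one for each vertex $c$. It has the following properties \cite[\S\S3.2--3.5]{six}. It is finite. For each set $\sigma$ of vertices, it retracts onto $\Gamma_\sigma=\langle\Gamma_c:c\in\sigma\rangle$ by killing the other $\Gamma_c$. The coset complex of $\Gamma_\sigma$ with respect to the subgroups $\Gamma_{\sigma\setminus\{c\}}$, $c\in\sigma$, is $(2g_2+2)$-large. This means that it is flag and has no induced cycles of length between $4$ and $2g_2+1$.

Let $H_c\le\Gamma^4$ be $\Gamma_c$ placed in coordinate $j(c)$ if $c$ is special, and placed diagonally otherwise. For a simplex $\sigma$ of $B$ put $H_\sigma=\langle H_c:c\in\sigma\rangle$. Put $j(\sigma)=j(c)$ if $\sigma$ has a special vertex $c$, and $j(\sigma)=1$ otherwise. The retractions show that coordinate $j(\sigma)$ maps $H_\sigma$ isomorphically onto $\Gamma_\sigma$, and that
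\begin{equation}\label{int}
H_\sigma\cap H_{\sigma'}=H_{\sigma\cap\sigma'}.
\end{equation}
Let $\Omega$ be a free right $\Gamma$-set with $n^7\le|\Omega|\le n^8$, and identify $\mathcal D$ with a subset of $\Omega$. A {\it sheet} is an element $t=(t_0,t_1,\dots,t_4)$ of $H\times\Omega^4$. The group $\Gamma^4$ acts freely on the sheets, preserving $t_0$.

We give distinct names to three kinds of objects: the words of $\mathcal D$; the {\it tags} $\chi\in\{1,\dots,J\}\times H\times\Omega$; and the pairs $(e,O)$, where $e$ is an edge of $B$ and $O$ is an $H_e$-orbit of sheets. The entries of a tag are its components. The entries of $(e,O)$ are $e,t_0,\dots,t_4$, where $t\in O$ is the sheet whose coordinate $t_{j(e)}$ lies in a fixed transversal for $\Gamma_e$. The first entry also records the kind, and unused entries are constant.

Suppose that we are given words $d(\chi)\in\mathcal D$ and $\Omega$-valued functions $f_i(t)$ independent of $t_{j(c_i)}$. Put $\chi_i(t)=(i,t_0,f_i(t))$. The finite set $P\subset[F_5,F_5]$ consists of the following words.

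(P1) For each vertex $c$ and orbit $tH_c$, the product of the words $w_{(e,tH_e)}^{\pm1}$ over the edges $e$ at $c$, taken in a fixed sense of rotation. The sign is plus if $e$ starts at $c$. For $c\in\partial B$ the product runs from the incoming boundary edge to the outgoing one. For $c=c_i$ it is followed by $w_{\chi_i(t)}^{-1}$.

(P2) The words $w_\chi w_{d(\chi)}^{-1}$ for all tags $\chi$.

(P3) With $k_d=w_dd^{-1}$, the words $[k_d,x]$, $k_xk_{x^{-1}}$ and $k_dk_{d'}k_{dd'}^{-1}$. Here $x$ is a generator, and $d$, $d'$ and their concatenation $dd'$ lie in $\mathcal D$.

The {\it output} of a sheet $t$ is $d(\chi_1(t))\cdots d(\chi_J(t))\in F_5$.

{\bf Lemma 1.} {\it The above data can be chosen, with $J$ independent of $B,\Gamma,n$, so that the outputs are exactly the elements $\varphi(\rho)$, $\varphi\in\Phi$, $\rho\in P$. Then the normal closure of $P$ is invariant under all moves.}

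{\bf Proof of Lemma 1.} First we assign a word $\rho(t)\in P$ to each sheet. If $t_0=(\varphi,*)$, we obtain $\rho(t)$ from $(t_1,t_2)$ by a fixed surjection of $\Omega^2$ onto the words (P2), (P3). Now let $t_0=(\varphi,c)$ and $j=j(c)$. Fix, once for all $c$, a bijection of sets $\Omega=H\times\Omega'$, and write $t_j=(t_j^H,t_j^{\Omega'})$. Identify $\Omega'$ with a transversal for $\Gamma_c$ in $\Omega$. Let $t'$ be obtained from $t$ by replacing $t_0$ with $t_j^H$ and $t_j$ with $t_j^{\Omega'}$. Let $\rho(t)$ be the word (P1) for $c$ and $t'H_c$. In this way every pair $(\varphi,\rho)$ arises from a sheet.

Consider the following $\Omega$-valued functions of $t$:

-- the projections $t_1,\dots,t_4$;

-- for $k\le6$ and $i,j\le4$, the entry with index $i$ in the name of $(e,t'H_e)$, where $e$ is the $k$-th edge at $c$, provided that $e$ exists and $j(e)=j$, and a fixed value otherwise;

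-- for each $\varphi$ and $i$, the $i$-th factor in a factorization of $\varphi(\rho)$ into words from $\mathcal D$, where $\rho$ is the word assigned to $(t_1,t_2)$.

Their number is bounded independently of $B,\Gamma,n$. Each depends only on $t_0$ and on two other coordinates, which are known in advance. For each such $f$ which does not involve $t_j$, add the function $f^{[j]}$ obtained by substituting $t_j^H$ for $t_0$. Call the resulting family $\mathcal F$. Every member of $\mathcal F$ omits one of $t_1,\dots,t_4$. The added functions do not involve $t_0$, so $\mathcal F$ is closed under these substitutions.

We shall take all $f_i$ from $\mathcal F$, with $j(c_i)$ a coordinate omitted by $f_i$. Then, for fixed $t_0=(\varphi,c)$, each entry of each name occurring in $\rho(t)$ is determined by $f(t)$ for some $f\in\mathcal F$. Indeed, $t_0'$ is determined by $t_{j(c)}$, and $f_i(t')=f_i^{[j(c)]}(t)$ for $c=c_i$.

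For each possible position of a syllable in a word (P1), and each $f\in\mathcal F$, reserve $6R_0L^2$ consecutive indices $i$ and put $f_i=f$. For each $t_0=(\varphi,c)$ and each position, select one $f$ which determines the syllable there. Let the corresponding words $d(i,t_0,f(t))$ spell the $\varphi$-image of this syllable. Reserve one more index for each function of the third kind. When $t_0=(\varphi,*)$, with $\varphi$ the move belonging to that function, let $d$ return its value. Let all remaining $d(\chi)$ be empty. Then the output of $t$ is $\varphi(\rho(t))$. The number $J$ and the numbers $j(c_i)$ were determined before $B$, so the construction is not circular.

For a fixed sheet $t$, the words (P1) label the cells of a disc diagram dual to $B$. Hence $\prod_iw_{\chi_i(t)}=1$ modulo $P$. By (P3), $d\mapsto k_d$ is the restriction of a homomorphism from $F_5$ to the center of the quotient. It vanishes on the output, which lies in $[F_5,F_5]$. By (P2), the output is therefore equal to $\prod_iw_{\chi_i(t)}=1$. \edvo

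Let $R$ be the normal closure in $F$ of the words $\rho(a,b,1,1,a^Nb^N)$, $\rho\in P$. By Lemma 1, the set of solutions of $P$ in $G=F/R$ is closed under the moves. Starting with $(a,b,1,1,a^Nb^N)$, we can build arbitrary elements $y,z\in G$ in the third and fourth places and then apply the ninth move. So every tuple $(y,z,1,1,y^Nz^N)$ is a solution, and $R$ is fully invariant. By (P3), $a$ and $b$ lie in $[G,G]Z(G)$, so $G/Z(G)$ is perfect.

It remains to find a group in which $(a,b,1,1,a^Nb^N)$ satisfies $P$ and $ab\ne ba$.

\medskip
{\bf 2.3. Regular maps.} All maps are circular, and their edges have length 1. We use 0-refinements \cite[\S11]{book} without mention, so submaps may be degenerate. For contiguity submaps see \cite[\S14]{book}. A graded map is an {\it A-map} if for each cell $\Pi$ of rank $r$:

(A1) $\partial\Pi$ is cyclically reduced and $|\partial\Pi|\ge r/\iota$;

(A2) the subpaths of $\partial\Pi$ of length at most $\max(r,2)$ are geodesic;

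(A3) if a cell has a contiguity submap of degree at least $\varepsilon$ to $\Pi$, then its contiguity arc on $\Pi$ is shorter than $(1+\gamma)r$.

A section of the contour with the properties (A2), (A3) is {\it smooth}. The arcs of a cell are smooth in the submaps not containing it. We use three facts about A-maps (Lemma 15.3, Theorem 17.1 and Corollary 16.1 of \cite{book}).

(O1) The side arcs of a contiguity submap of a cell of rank $r$ are shorter than $r/\iota$.

(O2) If the contour is $qp$ with $q$ smooth, then $(1-\beta)|q|\le|p|$.

(O3) If the map has cells and its contour has at most four sections, then some cell has disjoint contiguity submaps to them, at most one to each, of total degree greater than $1-\gamma$.

Our relators will satisfy (A2) only approximately, so we need a coarse version of this theory. A path is {\it $(L,\nu)$-straight} if each of its subpaths has length at most $Ld+\nu$, where $d$ is the distance between the endpoints of the subpath. For an arc of a cell, this is required in every submap which has the arc on its contour and does not contain the cell. A {\it strip} with {\it sides} $q,q'$ and {\it ends} $p,p'$ is a submap with contour $pqp'q'^{-1}$. If a side is an arc of a cell, this cell lies outside the strip. The strip is {\it $\omega$-thin} if paths joining its sides cut it into pieces of perimeter at most $\omega$. A cell $\pi$ {\it leans} on $q'$ if there is a strip with sides $q\subset\partial\pi$ and $q'$ such that $|q|\ge\eta|\partial\pi|$ and both ends have length at most $|\partial\pi|/K$.

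A map is {\it regular} if each cell $\Pi$ is given a number $\nu=\nu(\Pi)\ge1$ such that:

(R1) $|\partial\Pi|\ge K^{10}\nu$;

(R2) the arcs of $\Pi$ of length at most $K^6\nu$ are $(3D,\nu)$-straight;

(R3) no cell leans on an arc of $\Pi$ longer than $K^2\nu$.

A {\it contraction} of a path is obtained by replacing disjoint subpaths with paths ({\it chords}) which are at least $1/\theta$ times shorter. A contraction of a contraction is again one. In a $(5D,\nu)$-straight path the replaced subpaths have length at most $2\nu$.

{\bf Lemma 2.} {\it Let $\Delta$ be a regular map.

{\rm(a)} Its cells can be grouped into discs which are the cells of an A-map $\Delta^+$. Each disc $\Pi^+$ contains a distinguished cell $\Pi$ and has rank $\lceil K^4\nu(\Pi)\rceil$. The ring between $\partial\Pi$ and $\partial\Pi^+$ is $CK^2\nu(\Pi)$-thin, $\partial\Pi^+$ is a shortest loop around this ring, and $|\partial\Pi|\le5D|\partial\Pi^+|$.

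{\rm(b)} All arcs of a cell $\Pi$ are $(5D,\nu(\Pi))$-straight.

{\rm(c)} $\sum_\Pi|\partial\Pi|^2\le\kappa|\partial\Delta|^2$, where $\kappa=200D^2$.}

{\bf Lemma 3.} {\it Let $\Sigma$ be a regular map with contour $pqp'q'^{-1}$. Suppose that $q$ is $(5D,\nu)$-straight and no cell leans on a subpath of $q$ longer than $k$, where $k,\nu\ge0$. Then $q'$ has a contraction $q'_*$ with the following property. Each point of $q$ farther than $C(|p|+|p'|+k+K\nu)$ from its endpoints lies within $C(k+K\nu)$ of a path of length at most $k/20+CK\nu$ joining $q$ to $q'_*$.}

If $k=\nu=0$, these points lie on $q'_*$. If $q'$ is $(5D,\nu')$-straight, then the strip is $C(k+K\nu+\nu')$-thin away from its ends.

We prove the two lemmas together by induction on the number of cells. Lemma 3 for $\Sigma$ uses only Lemma 2(a) for $\Sigma$.

{\bf Proof of Lemma 3.} We work in $\Sigma^+$. Choose contractions $q_*,q'_*$ so that the strip between them has the fewest cells, and then the least perimeter. By (O1) and (O2), no cell of this strip has degree greater than $1-\theta/2$ to $q_*$ or $q'_*$, or greater than $0.51$ to a geodesic. If $\pi^+$ has degree at least $\theta/10$ to $q_*$, then either $|\partial\pi|\le CK\nu$ or $\pi$ leans on a subpath of $q$. In both cases $|\partial\pi^+|\le k_0=20k/\theta+CK\nu$.

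It suffices to consider a point $x$ of $q_*$. The {\it foot} of an end is its endpoint on $q_*$. Put $\Lambda=1000D/\theta$. Consider the substrips with $x$ on the first side such that each end $s$ is geodesic and has its foot farther than $\Lambda(|s|+k_0)$ from $x$. Take one with the fewest cells. If it has none, then $x\in q'_*$. Otherwise take the cell given by (O3), of perimeter $l$, and let $s,s'$ be the ends. Either its degree to $q_*$ is at least $\theta/10$ and $l\le k_0$, or its total degree to the ends is at least $\theta/3$ and $l\le4(|s|+|s'|)/\theta$. If it were contiguous to both ends, the feet would be too close for $x$ to lie between them, since $q$ is straight. So assume that it is not contiguous to $s'$.

Suppose that it is contiguous to only one side. Then its degree to $s$ is at least $\theta/3$, and we can cut off the corner containing it. This replaces a part of $s$ of length $l'\ge\theta l/4$ by a path of length at most $2\gamma l\le l'/2$. The foot moves by at most $2l'$, and we get a smaller admissible substrip.

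So the cell is contiguous to both sides, and a path $s_1$ of length at most $2\gamma l$ joins the sides between the cell and $s'$. If the degree to $q_*$ is less than $\theta/10$, then $l\le4|s|/\theta$. Replacing $s$ by $s_1$ then at least halves this end and moves its foot by at most $9|s|/\theta$. This again contradicts minimality. Hence $l\le k_0$, and $s_1$ has the required length. If the cell is not contiguous to $s$, there is a similar path on its other side. If it is, $x$ cannot lie between $s$ and $s_1$. Thus either $x$ is within $Ck_0$ of $s_1$, or we can cut along one of these paths and discard the cell. The latter is impossible. \edvo

{\bf Proof of Lemma 2.} (a) Treat the cells in order of decreasing $\nu$, skipping those already absorbed. Given $\Pi$, consider the discs which contain $\Pi$, contain no cells of earlier discs, and whose contour can be reached inside the ring from each vertex of $\partial\Pi$ in at most $K^5\nu$ steps. Let $\Pi^+$ be such a disc of least perimeter. Its contour cannot be shortened inside the ring. Apply Lemma 3 to the parts of the ring lying along arcs of $\Pi$ of length $K^6\nu$. It shows that the ring is $CK^2\nu$-thin. By (R2), an arc of $\Pi$ longer than $K^6\nu/2$ is then at most $4D$ times longer than the corresponding arc of $\Pi^+$. This gives (A1).

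An arc of $\Pi^+$ not longer than its rank cannot be shortened across a submap which does not contain $\Pi^+$. Indeed, by (c) the cells of such a submap have perimeter at most $CK^4\nu$. So it contains no earlier disc, and it could be added to $\Pi^+$. Together with (A3) this implies (A2), by induction on the number of cells: a shorter path on the other side of $\Pi^+$ would contradict (O2) for the complementary arc.

Suppose that (A3) fails for a contiguity submap of $\pi^+$ to $\Pi^+$, and choose it with the fewest cells. It is an A-map with smooth contiguity arcs. It remains an A-map if we attach along the first arc a cell with the rank of $\pi^+$ and a very long contour. By (O1), its side arcs are shorter than $CK^4\nu(\pi)$. If $|\partial\pi|\le CK^3\nu(\Pi)$, then by (O2) the arc on $\Pi^+$ is shorter than the rank of $\Pi^+$. Otherwise $\pi$ leans on the corresponding arc of $\Pi$, and (R3) gives the same conclusion. This is a contradiction.

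(b) Apply (a) to the union of $\Pi$ with the given submap. By (R1) and (c), a cell on the contour can be absorbed only into a ring, and if $\Pi$ is absorbed we first lengthen the free part of its contour, which preserves regularity. So we may assume that $\Pi$ is distinguished. Now use (R2) for short arcs. For long arcs use (O2) and the comparison of arcs of $\Pi$ and $\Pi^+$.

(c) Use a second induction, on $l_0=|\partial\Delta|$. Divide the contour into four sections of length at most $l_0/2$. If one of them has a chord, cut along it; the squares of the two new perimeters have sum at most $l_0^2$. Otherwise let $\pi^+$ be given by (O3), and let $l$ be its perimeter. By Lemma 3, its ring and its contiguity submaps can be cut into pieces of perimeter at most $CK^5\nu(\pi)$ and of total perimeter at most $Cl$. By induction they contribute at most $\kappa l^2/K$. The remaining cells other than $\pi$ lie in at most four submaps of total perimeter at most $l_0-l/2$. So the whole sum is at most $25D^2l^2+\kappa l^2/K+\kappa(l_0-l/2)^2\le\kappa l_0^2$. \edvo

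\medskip
{\bf 2.4. An auxiliary presentation.} We define a group $T$ whose generators have positive integer lengths and whose relators have positive {\it costs}. The generators $a,b$ have length 1. An edge labelled by a letter of length $\ell$ is regarded as a path of $\ell$ unit edges, so a path may begin or end inside a letter. The cost of a diagram is the sum of the costs of its cells. The cost of a word is the least cost of a diagram for it, and a diagram attaining this cost is {\it minimal}. We write $W\approx1$ if $W$ costs at most $K|W|^2$, and $W\approx W'$ if $W'W^{-1}\approx1$.

A non-empty word $Z$ is {\it taut} if no subpath $q$ of $Z^\infty$ with $|q|\le|Z|$ is $\approx$ to a path shorter than $\tau|q|$. A taut word $Z$ is {\it simple} if there is no relation $Z\approx gY^jg^{-1}$ with $|Y|<|Z|$ and $|g|,|Y^j|\le K|Z|$. A tuple of words $(u,v,y,z,A)$ is {\it normal}, of {\it size} $m=|A|$, if

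-- $A=Z^f$ with $Z$ simple and $f\ne0$;

-- $u,v,y,z$ have length at most $C_1m$, where $C_1$ is the constant of Lemma 7;

-- $u\not\approx Z^j$ whenever $|Z^j|\le Km$.

We list the normal tuples in order of size. A tuple of size $m$ is called a {\it copy} unless it is conjugate, in the sense of $\approx$ and by a word of length at most $Km$, to an earlier copy. For a copy $\lambda$ of size $m$ put
$$s=nm,\qquad \ell=\lfloor s/(g_2K^{22})\rfloor .$$
We introduce new letters of length $\ell$, called {\it $\lambda$-letters}, and new relators. In their description, words of $F_5$ are evaluated at $\lambda$. By the choice of $R_0$, the words of $\mathcal D$ then have length at most $\ell/K^{20}$.

For each sheet $t$ take a copy $B_t$ of the 1-skeleton of $B$. Label every inner edge of every $B_t$ by its own $\lambda$-letter. Label the boundary edge starting at $c_i$ by $d(\chi_i(t))$, and the other boundary edges by the empty word. For a simplex $\sigma$ and an $H_\sigma$-orbit $O$, let $X(\sigma,O)$ be the union of the copies of $\sigma$ in the graphs $B_t$, $t\in O$. In this union the vertex $c$ of $B_t$ is identified with the vertex $c$ of $B_{t'}$ if $tH_c=t'H_c$.

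An {\it E-graph} is $X(e,O)$, for an inner edge $e$, together with an apex joined to each vertex by a {\it spoke}, which is a path of $g_1$ new $\lambda$-letters. A {\it V-graph} is obtained from $X(\sigma,O)$, for a triangle $\sigma$, in two steps. First complete all its subgraphs $X(e,O')$ with $e$ inner to E-graphs. Then join a new apex to each vertex by a spoke of $g_2$ new $\lambda$-letters. Distances in these graphs count $\lambda$-letters only. For a boundary edge $e=(c,c')$, all edges of $X(e,O)$ at a vertex over $c$ have the same label $d$. We cancel the resulting pairs $d^{-1}d$ in labels of paths, so at most two words of $\mathcal D$ stand between consecutive $\lambda$-letters.

For $x=(e,O)$ with $e$ inner, let $\xi_x$ be the label of the two spokes leading from the apex of one adjacent V-graph, through the apex over $X(e,O)$, to the apex of the other. It is directed as the edge dual to $e$. For a boundary edge $e=(c,c')$, let $\xi_x$ be the label of the spoke from the apex of the adjacent V-graph to a fixed vertex of $X(e,O)$ over $c'$.

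The relators of the copy $\lambda$ are of four types.

(S) The label of a closed path in some $B_t$ with $k>0$ inner and $k'$ boundary edges. It costs $(k+\delta k'-1)\ell^2$, where $\delta=4J_0/|\partial B|$ and $J_0=(2g_2K^{23})^2$.

(E) The label of a closed path with $x\ge g_1$ letters in an E-graph. It costs $g_1x\ell^2$.

(V) The label of a closed path with $x\ge g_2$ letters in a V-graph. It costs $g_2x\ell^2$.

(W) The words $w_x\xi_x^{-1}$, $w_\chi d(\chi)^{-1}$ and $w_dd^{-1}$. Each costs the square of its length.

This is a legitimate recursion on $m$. The definition of the copies of size $m$ involves only words of length at most $K^2m$ and diagrams of cost at most $K^5m^2$. As $n$ is large, these involve only the finitely many copies of smaller size.

Every copy satisfies $P$ in $T$, and each $\rho(\lambda)$ costs at most $Cs^2$. For (P2) and (P3) this follows from (W). For (P1), replace the code words using (W), and join each apex met on the way around $c$ to the vertex $c$ of $B_t$ through the appropriate $X(e,O)$ or its cone. The word becomes a product of conjugates of at most six V-relators, each with at most $3g_2$ letters.

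We put $\nu=K\ell$ for E-cells, $\nu=Kg_1\ell$ for V-cells and $\nu=s/K^{20}$ for W-cells. The visits to $\partial B$ divide the path of an S-cell into {\it letter arcs}, whose interiors avoid $\partial B$, and boundary arcs. For an S-cell, $\nu$ is the least length of a letter arc divided by $K^{10}$.

{\bf Proposition 1.} {\it Every minimal diagram is regular and has the following property.

$(*)$ Let $Z$ be taut. If a cell leans on a $Z$-periodic subpath $q$ of the contour, and $q$ is $(D,0)$-straight in the strip between them, then $|q|\le(1+\tau/5)|Z|$.}

Costs are multiples of $1/|\partial B|$, so we may argue by induction. Fix $E_0$ and assume Proposition 1 for the diagrams of cost less than $E_0$. A cell of such a diagram costs at most twice the square of its perimeter. This is clear for E-, V- and W-cells, and for S-cells it is a part of Lemma 9 at the earlier steps of the induction. By Lemma 2(c),
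\begin{equation}\label{quad}
\text{a word $W$ of cost less than $E_0$ costs at most $2\kappa|W|^2$, and so }W\approx1.
\end{equation}
Call a word {\it short} if its length is at most $\sqrt{E_0}/K$. By (\ref{quad}), a product of ten conjugates of short words $\approx1$ is again $\approx1$. Hence we may calculate with $\approx$ as with equality in a group, as long as all words are short. We may also speak of points, distances and left translations in the corresponding part of the Cayley graph. Lemmas 5--7 are understood in this sense, for data so small that words $K^4$ times longer are still short. They will be applied only to lengths at most $K^7\nu$ in the presence of a W-cell, or at most $K^2m$ in the presence of an S-cell. This is allowed, since these cells cost at least $s^2$ and $\ell^2$.

\medskip
{\bf 2.5. Periodic words.}

{\bf Lemma 4.} {\it Let $Z$ be taut. In a minimal diagram of cost less than $E_0$, a $Z$-periodic subpath of the contour is $(D,0)$-straight, and no cell leans on a part of it longer than $2|Z|$.}

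{\bf Proof of Lemma 4.} The second claim follows from the first and $(*)$. Let $q$ be a shortest periodic subpath with $|q|>D|p|$, where $p$ is a geodesic with the same endpoints. Since $q$ is reduced, there are cells between $q$ and $p$. Take $\pi^+$ from (O3), of perimeter $l$. Its contiguity arc $q_0\subset q$ has length at least $0.4l$. Apply $(*)$ to $q_0$ with one edge removed; this gives $|q_0|\le(1+\tau/4)|Z|$. By tautness and (\ref{quad}), the endpoints of $q_0$ are at distance at least $\tau|q_0|/2$. Hence $\pi^+$ also has a contiguity arc $p_0\subset p$, with $|p_0|\ge0.1\tau l$ and $|q_0|\le(D/5)(|p_0|+4\gamma l)$. The two remaining parts of $q$ are straight. Therefore $|q|\le D|p|-0.8D|p_0|+5D\gamma l\le D|p|$, a contradiction. \edvo

Thus Lemma 3 applies to these paths with $k=2|Z|$, $\nu=0$. A {\it $Z$-line} is a path labelled by $Z^\infty$. Its {\it shift} is the element translating it by one period. By Lemma 3, a segment of the line and a geodesic with the same endpoints are $C|Z|$-close, so distances along the line are additive up to $C|Z|$. An {\it axis} of $g$ is a line of a simple word such that $g$ is a power of its shift.

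{\bf Lemma 5.} {\it Let a word $Q$ represent an element $g\ne1$.

{\rm(a)} There are a taut word $Q_0$ with $|Q_0|\le|Q|$ and a $Q_0$-line with shift $g$ which passes within $2\tau|Q|$ of the path $Q^\infty$ and within $0.51|Q|$ of its origin.

{\rm(b)} The element $g$ has an axis $\mathcal L$ with period $Z$, where $|Z|\le|Q_0|$. If $g$ is the $j$-th power of its shift, then $|Q_0|/C\le|Z^j|\le C|Q_0|$. For every point $o$ and every non-zero power $g'$ of this shift,
\begin{equation}\label{axis}
d(o,\mathcal L)\le0.51\,d(o,g'o)+C|Z|.
\end{equation}}

{\bf Proof of Lemma 5.} (a) While the period is not taut, contract the path periodically. If some part of the original path survives, it lies within $|Q|/2$ of a translate of the origin. Otherwise, when its last part disappears, the period has length at most $\tau|Q|$ and the path passes within $\tau|Q|$ of $Q^\infty$. Now use induction on $|Q|$.

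(b) If $Q_0$ is not simple, it is conjugate to a power of a shorter word. By induction we get an axis within $CK|Q_0|$ of the $Q_0$-line. The axis and any taut line with shift $g'$ are straight and stay at a bounded distance from each other. Comparing long segments gives the estimate for $|Z^j|$. Lemma 3 shows that the two lines are $C|Z|$-close. Together with (a) this gives (\ref{axis}). \edvo

Two lines have an {\it $\omega$-overlap of size $x$} if two points of the first, at distance at least $x$ from each other, lie within $\omega$ of the second.

{\bf Lemma 6.} {\it There are constants $C_2,C_3,C_4$ with the following properties. Let $\mathcal L$ be a $Z$-line with shift $z$, where $Z$ is simple.

{\rm(a)} If $\mathcal L$ and $g\mathcal L$ have an $\omega$-overlap of size $C_2\omega+C_3|Z|$, then $g\in\langle z\rangle$.

{\rm(b)} Let $Y$ be simple and $|Y|\ge|Z|$. If a $Y$-line with shift $y$ and $\mathcal L$ have an $\omega$-overlap of size $C_2\omega+C_4|Y|+C_3|Z|$, then $|Y|=|Z|$ and $y=z^{\pm1}$.}

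{\bf Proof of Lemma 6.} By Lemma 3, after a loss of $C_2\omega$ and of boundedly many periods, the overlapping lines are close to within boundedly many periods. This defines $C_2$.

We first derive (b) from (a) for $Z$. The lines $\mathcal L$ and $y\mathcal L$ have a $C|Y|$-overlap to which (a) applies, if $C_4$ is large; this choice of $C_4$ does not depend on $C_3$. So $y\in\langle z\rangle$, and $|Y|=|Z|$ because $Y$ is simple. By symmetry, once (a) is known for all words of this length, $y=z^{\pm1}$.

We prove (a) by induction on $|Z|$. Near the middle of the overlap, Lemma 3 gives $x,x'\in\mathcal L$ with $d(x,gx')\le|Z|/10$. Multiplying $g$ on the right by a power of $z$, we arrange that $d(x,x')\le|Z|/2$. Suppose that $g\ne1$. By Lemma 5 it has an axis with period of length at most $0.6|Z|$. Take two points of $\mathcal L$ in the overlap, on opposite sides of $x'$, equally far from it, and at distance at least $(C_3-C)|Z|$ from each other. By additivity of distances, $g$ permutes them up to an error $C|Z|$. Hence $g^2$ moves each by at most $C|Z|$. By (\ref{axis}) both lie within $C|Z|$ of the axis of $g$. If $C_3-C\ge C_2C+C_4+0.6C_3$, this contradicts (b) for the shorter period. \edvo

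We note two consequences. First, if $g$ conjugates a non-zero power of $z$ into $\langle z\rangle$, then $g\in\langle z\rangle$. Second,
\begin{equation}\label{junc}
Z^iUZ^j\ \text{ is }\ (3D,\,C(|U|+|Z|))\text{-straight if }U\notin\langle Z\rangle .
\end{equation}
Indeed, let $q_1Uq_2$ be a subpath, say with $|q_1|\ge|q_2|$, and let $p$ be a geodesic closing it. Apply Lemma 3 to $q_1$ and the rest of this loop. By Lemma 6(a), the points of $q_1$ close to $q_2$ lie within $C(|U|+|Z|)$ of $U$. The other points are close to $p$ or to the chords at its endpoints. Hence $|q_1|\le D|p|+D\theta(|p|+|q_1|)+C(|U|+|Z|)$, which gives (\ref{junc}).

For a normal tuple, (\ref{junc}) with $U=u$ shows that no $T_k$ lies in $\langle Z\rangle$, since $N_1\gg C_1$.

{\bf Lemma 7.} {\it Let $u,v$ be non-commuting elements. After a conjugation by a word of length at most $CN(|u|+|v|)$, we have $u^Nv^N=Z^f$ with $Z$ simple, $f\ne0$, $u\notin\langle Z\rangle$ and $|u|,|v|\le C_1|Z^f|$.}

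{\bf Proof of Lemma 7.} Put $g=u^Nv^N$. Let $\mathcal L_u,\mathcal L_v$ be axes, and $r$ the greater of the lengths of their periods. By Lemma 6, $\mathcal L_u$ has no $\omega$-overlap of size $C(\omega+r)$ with $\mathcal L_v$, $u^N\mathcal L_v$ or $g^{\pm1}\mathcal L_u$, since $u$ and $v$ would then commute. In particular, a shortest path $p$ between the two axes lies within $C(|u|+|v|)$ of the origin. Let it join $o_1\in\mathcal L_u$ to $o_2\in\mathcal L_v$. Let $Q$ be the broken geodesic through $o_2,o_1,u^No_1,u^No_2,go_2$, and $U,V$ its second and fourth sides. Then $|Q|\ge Nr/D$, so terms $Cr$ are negligible in comparison with $|Q|$.

We claim that $g$ moves each point $x$ of $Q^\infty$ by more than $10^{-5}|Q|$. Suppose not.

Let $|U|\ge|Q|/100$; the case $|V|\ge|Q|/100$ is symmetric. Close up the period from $x$ to $gx$ by a geodesic. This polygon contains at least half of a translate of $U$, which we replace by the nearby segment of the axis. Apply Lemma 3 to this segment. Chords occur only at the corners, and together with the closing side they have length at most $2\cdot10^{-5}|Q|$. So another side of the polygon has a $Cr$-overlap of size $10^{-4}|Q|$ with $\mathcal L_u$. For the translates of $U$ and $V$ this was excluded above. A translate of $p$ in the polygon has an endpoint on $\mathcal L_v$ or $u^N\mathcal L_v$, both at distance $|p|$ from $\mathcal L_u$. So it is close to $\mathcal L_u$ only near its other endpoint, a contradiction.

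Let $|U|,|V|<|Q|/100$, so that $|p|\ge0.49|Q|$. The point $x$ is within $0.26|Q|$ of a $\langle g\rangle$-translate of some $o_i$. So $g$ moves this $o_i$ by at most $0.53|Q|$. But $d(o_1,go_1)\ge d(o_1,v^No_1)-|U|>0.9|Q|$ by (\ref{axis}), and similarly for $o_2$. The claim is proved.

Thus $g\ne1$, and $|Q_0|\ge10^{-6}|Q|$ by Lemma 5(a). Both $u$ and $v$ move $o_1$ by at most $C|Q|$, and the axis of $g$ passes within $C|Q|$ of $o_1$. Lemma 5(b) now gives the estimates. If $u$ lay in $\langle Z\rangle$, so would $v^N$, and hence $v$. \edvo

{\bf Lemma 8.} {\it Let arcs $q,q'$ of two W-relators of cost at most $E_0$ be the sides of an $\omega$-thin diagram whose pieces have labels $\approx1$. Suppose that $q$ contains $100$ blocks, and that the parameters of the relators satisfy $\max(\nu,\nu')\le\omega\le CK^2\max(\nu,\nu')$ and $K\omega\le\min(s,s')$. Then the relators coincide and are read in the same direction. Moreover, a path of length at most $C\omega$ with label $\approx1$ joins a vertex of $q$ to the same vertex of the relator on $q'$.}

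{\bf Proof of Lemma 8.} Pass to a part of the diagram containing ten blocks of $q$, in which neither arc passes the end of its code word or a change of sign. Let $Z,Z'$ be the two simple words. The powers of $A$ have length at least $K\omega$. The periods and the words $T_k$ are shorter than $\omega$. By Lemma 6(b), overlapping powers on the two sides have the same shift, up to inversion. By Lemma 6(a), two consecutive powers on one side cannot both overlap the same line, as $T_k\notin\langle Z\rangle$. So the powers on the two sides correspond bijectively and in order, and their endpoints are $C\omega$-close.

After conjugating the second copy by a word of length at most $C|Z|$, we have $A=Z^f$ and $A'=Z^{f'}$. Let $A^{e_i}$ and $A'^{e'_i}$ be the $i$-th powers, and $U_i,U_i'$ the words following them. By Lemma 6(a), the paths joining the initial and the terminal points of these powers are equal to some $Z^{a_i}$ and $Z^{b_i}$. Moving along the diagram piece by piece, we get
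$$a_i+f'e_i'=fe_i+b_i,\qquad U_iZ^{a_{i+1}}=Z^{b_i}U_i'.$$
Since $U_i\notin\langle Z\rangle$, the second equation determines $b_i$ and $a_{i+1}$ from $U_i,U_i'$. So $a_i$, $b_i$ and $f'e_i'-fe_i$ depend only on $i$ modulo 7.

On each residue class, the two sequences $(\epsilon_j)$ therefore differ by an invertible affine map, and possibly by a reversal. The only equal neighbours in them are the pairs $0,0$, so the map is linear. The least positive term is 1, so the map is the identity. This term follows $0,0$, so there is no reversal. Hence the names, the block numbers and the positions in the blocks agree, $f=f'$, and $a_i=b_i$. Since $T_1=T_2=T_4=T_6$, all $a_i$ are equal.

So the two copies are conjugate. By (\ref{junc}), applied to $u$, the conjugator has length at most $C\max(m,m')$. By the definition of copies they coincide. The conjugator now commutes with $A$ and with $u$, so it is trivial. It is the label of the required path. \edvo

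\medskip
{\bf 2.6. Cells of types S, E and V.} Here $\Delta$ is a minimal diagram of cost at most $E_0$. Its subdiagrams with fewer cells are minimal and regular.

{\bf Lemma 9.} {\it The path of an S-cell $\Pi$ of $\Delta$ is simple, and no other S-cell of the same copy shares one of its letter edges. Its boundary arcs have labels of length at most $\nu(\Pi)/K$, and $\Pi$ costs at most $2|\partial\Pi|^2$.}

{\bf Proof of Lemma 9.} We first show that the label of $\partial B_t$ costs at most $K^2s^2\le J_0\ell^2$. By Lemma 1 it is freely equal to $\rho(\lambda')$, where $\rho\in P$ and $\lambda'$ is obtained from $\lambda$ by a move. The first eight moves preserve normality. For the ninth, suppose that $y,z$ commute. As $\rho\in[F_5,F_5]$, the word is then a product of at most $Cn^2$ conjugates of $[y,z]^{\pm1}$, each of cost at most $CKm^2$. Otherwise Lemma 7 applies. So in the remaining cases $\lambda'$ is conjugate, by a word of length at most $CKm$, to a copy $\mu$ of size at most $Cm$. Passing from $\rho(\lambda')$ to $\rho(\mu)$ takes at most $Cn$ substitutions, each of cost at most $CK^3m^2$. Finally, $\rho(\mu)$ costs at most $Cs^2$.

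In particular, a closed path of $k'$ boundary edges costs at most $\delta k'\ell^2/4$. Splitting an S-relator at a repeated vertex thus lowers the cost. So does merging two S-cells along a common letter, which belongs to only one sheet. A boundary arc has at most $3|\partial B|/4$ edges. Otherwise, replacing it by its complement would save more than $2J_0\ell^2$ at the price of one loop $\partial B_t$.

If $\Pi$ has only one letter arc, of $k$ edges, its boundary arc therefore has at most $9k$ edges. Its label has length at most $9k\ell/K^{20}$. If there are several letter arcs, each has at least $1/(6\delta)$ edges. Indeed, an arc of $k$ edges can be closed along $\partial B$ and split off, which changes the cost by at most $(6\delta k-1)\ell^2$. In this case the boundary arcs have labels of total length at most $J\ell$ and contribute at most $4J_0\ell^2$ to the cost. Since $J,J_0$ do not depend on $B$, and $\delta$ is small when $B$ is large, both estimates follow. \edvo

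Consequently, on an arc of length $x$ of an S-, E- or V-cell, the letters not belonging to its own copy have total length at most $\nu+x/K$. Moreover, for any cell $\pi$ of $\Delta$,
\begin{equation}\label{share}
\begin{array}{c}\text{an arc of $\pi$ of length $x$ shares with the letter arcs}\\
\text{of an S-cell a total length of at most }\nu(\pi)+x/K.\end{array}
\end{equation}
Indeed, the letters of the S-cell are distinct and belong to one sheet. An E- or V-graph of the same copy contains at most three of them. The distinct letters of a W-relator have total length at most $\nu$. The other cases have just been considered.

{\bf Lemma 10.} {\it In a subdiagram not containing an S-cell $\Pi$, a part $q$ of a letter arc of $\Pi$ is geodesic, and no cell leans on it.}

{\bf Proof of Lemma 10.} Use induction on the number of cells. If $\pi$ leans on $q$, Lemma 3 with $k=\nu=0$ applies to the strip between them. The arc of $\pi$ is straight by Lemma 2(b), so its chords have total length at most $|q|/100$. Hence at least half of $q$ lies on $\partial\pi$, and $|q|\ge|\partial\pi|/C$. This contradicts (\ref{share}). By (O3) there are now no cells between $q$ and a geodesic with the same endpoints. Since $q$ is reduced, it is geodesic. \edvo

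{\bf Lemma 11.} {\it A closed path with $x<g_1$ letters in an E-graph has a freely trivial label. A closed path with $x<g_2$ letters in a V-graph costs at most $20g_1x\ell^2$. In a minimal diagram, the arcs of length at most $K^8\nu$ of an E- or V-cell are geodesic in its graph.}

{\bf Proof of Lemma 11.} After removing spurs, these paths avoid the spokes leading to the apex of the graph. The graph $X(e,O)$ is the coset complex of $\Gamma_e$, so its girth exceeds $2g_2$. This proves the first claim.

For a triangle $\sigma$, the coset complex of $\Gamma_\sigma$ has triangles $t\in O$, edges $tH_c$ and vertices $tH_e$. Our path gives a loop of length at most $2x$ in it, which lists the subgraphs $X(e,O')$ and their cones as they are visited. By largeness, this loop can be cut by diagonals into at most $2x$ triangles. Dually, our path is a product of conjugates of at most $2x$ triangles of sheets and of closed paths in these subgraphs, with at most $7x$ letters in all. For a boundary edge $e$ such paths have freely trivial labels. This proves the second claim.

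In particular, every closed path with $x$ letters costs at most $g_1x\ell^2$ in an E-graph and $g_2x\ell^2$ in a V-graph. Shortening an arc saves at least $g_1\ell^2$ or $g_2\ell^2$, respectively. This exceeds the cost of the short loop which is split off. \edvo

{\bf Lemma 12.} {\it Let $X$ be an E- or V-graph of a copy $\lambda$, and $\nu$ the number assigned to its cells. Let $\Sigma$ be a minimal diagram of cost less than $E_0$ with contour $pqp'q'^{-1}$, where $q$ reads a geodesic of $X$ with $x$ letters.

{\rm(a)} If $|\partial\Sigma|\le K^8\nu$, then $x\le1000(y+1)$, where $y$ is the number of $\lambda$-letters on $p,p',q'$. If $q'$ is an arc of an S-cell of $\lambda$, its letters need not be counted.

{\rm(b)} Let $|\partial\Sigma|\le K^7\nu$. Suppose that $q'$ reads a path in a graph $X'$ of $\lambda$. Suppose also that either $X'$ has the type of $X$ and this path is geodesic, or $q'$ is an arc of an E-cell lying with $\Sigma$ in a minimal diagram. Let $x>10^4(y+1)+\nu/\ell$, where $y$ counts the $\lambda$-letters on $p,p'$. Then $X=X'$. Moreover, the label of each end is $\approx$ to the label of a path in $X$, with at most $1000(y+1)$ letters, between the corresponding endpoints of the two paths.}

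{\bf Proof of Lemma 12.} By Lemma 2(c), the only cells of $\Sigma$ containing $\lambda$-letters are S-cells of $\lambda$ and, if $X$ is a V-graph, E-cells of $\lambda$. All other such cells are too long.

Divide each edge carrying a $\lambda$-letter into two halves and give them {\it marks}. Halves of spoke letters get distinct marks. A half adjacent to the vertex $c$ of $B_t$ gets the mark $(c,t)$ if $c$ is inner, and $(\partial,t)$ otherwise. At every corner of an S-cell, including the corners occupied by boundary arcs, the two neighbouring halves have the same mark. Draw a curve across each half and continue it around such corners. If $q'$ lies on an S-cell, do the same at its corners. We obtain disjoint curves ending on E-cells and on $\partial\Sigma$. A curve whose mark is not of the form $(\partial,t)$ shows that the paths at its two ends pass through the same vertex of $\Sigma$, and through corresponding vertices of their graphs. A geodesic of an E- or V-graph uses at most one letter of each sheet, so no curve has both ends on $q$.

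By (\ref{int}), the sheets common to the graphs of two simplices $\sigma,\sigma'$ lie in one $H_{\sigma\cap\sigma'}$-orbit. Hence, if a graph $X_1$ is not contained in a graph $X_2$, their common marks occupy a set of diameter at most 4 in an E-graph $X_1$, and at most $2g_1+4$ in a V-graph $X_1$.

Group parallel curves into maximal {\it bundles}, and call a bundle {\it long} if it has more than ten curves. By Lemma 11, a long bundle from an E-cell to another path implies that the graph of the cell is contained in the graph of this path. There is no long bundle between E-cells. Otherwise we could merge them, or split the cell if they coincide, and cancel an edge at a lower cost. The long bundles from an E-cell to a geodesic side occupy at most half of its contour plus four halves, since the complementary arc is a path in the same graph.

In (a), ignore the distinction between $q'$ and the ends. Suppose that there are $f$ E-cells, with $l_1,\dots,l_f\ge2g_1$ halves. By Euler's formula there are at most $3(f+4)$ bundles. So
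$$\sum(l_i/2-4)\le60(f+4)+2y+8 .$$
Hence $\sum l_i\le50(y+1)$. The curves from $q$ go to these cells or to the ends, and (a) follows.

In (b), call an E-cell a {\it bridge} if it has long bundles to both sides. Consider the first and the last curves from $q$ which end on $q'$ or on a bridge. The same count applies to the parts of $\Sigma$ which they cut off. So these curves exist, and they start within $1000(y+1)$ letters of the endpoints of $q$. Their marks occur in $X'$ and are more than $\nu/\ell$ apart in $X$. Therefore $X\subset X'$, and so $X=X'$.

A bridge has common vertices with both sides. If there are no bridges, the count shows that most curves from $q$ end on $q'$, so the sides themselves have a common vertex. In both cases the label of $p$ is $\approx$ to the label of a path in $X$ of length at most $C|\partial\Sigma|$. By Lemma 11 we may take this path geodesic, and then (a) bounds its length. The same holds for $p'$. \edvo

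{\bf Lemma 13.} {\it Let a strip in $\Delta$ have as one side an arc of an S-, E- or V-cell $\pi$, and put $\nu=\nu(\pi)$. Suppose that this arc is $(5D,\nu)$-straight in the strip, and no cell of the strip leans on a part of it longer than $K^2\nu$. Let the other side $q$ be $(D,0)$-straight and $Z$-periodic, with $Z$ taut. If $|q|\ge K^3\nu$ and the ends are not longer than $|q|/\sqrt K$, then $|q|\le(1+\tau/5)|Z|$.}

{\bf Proof of Lemma 13.} By Lemma 3, the strip is $CK^2\nu$-thin outside parts of length $C|q|/\sqrt K$ at its ends.

Let $\pi$ be an S-cell. By Lemmas 10 and 3, the letter arcs in the thin part lie on $q$, except for parts of length $CK^2\nu$ at their ends. So distinct letters occupy at least $(1-\tau/10)|q|$ of $q$. Their total length is at most $|Z|$.

Let $\pi$ be an E- or V-cell, and suppose that $|q|>(1+\tau/5)|Z|$. In the thin part take two subpaths of $q$ of length $K^{5/2}\nu$ which differ by one period. Glue the two corresponding substrips along these subpaths, and replace the result by a minimal diagram. It costs at most $CK^5\nu^2<E_0$, and Lemma 12(b) applies. Together with the part of the strip along one period, this expresses a conjugate of $Z$ as the label of a closed path of length at most $C(|Z|+K^3\nu)$ in the graph of $\pi$. By (\ref{quad}) and Lemma 11, $Z$ costs at most $C(|Z|+K^3\nu)^2$. This is at most $K|Z|^2$ if $|Z|\ge K^3\nu$, and less than $E_0$ otherwise. In both cases $Z\approx1$, contrary to tautness. \edvo

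\medskip
{\bf 2.7. Proof of Proposition 1.} Let $\Delta$ be minimal of cost $E_0$. Condition (R1) holds by the choice of $\nu$.

We check (R2). For E- and V-cells it follows from Lemmas 11 and 12(a). An arc of length at most $K^6\nu$ of a W-cell meets at most one junction between powers of $A$, and Lemma 4 or (\ref{junc}) applies. The junction containing the end of the code word may lie in $\langle Z\rangle$, but the powers adjacent to it have the same sign, so Lemma 4 is enough there. Such an arc of an S-cell has the form $q_1Uq_2$, where $q_1,q_2$ are parts of letter arcs and $|U|\le\nu/K$. Say $|q_1|\ge|q_2|$, and let $p$ close the arc. By Lemmas 10 and 3, $q_1$ lies on a contraction of $Uq_2p$. It has no letters in common with $q_2$. So $|q_1|\le|p|+|U|+\theta(|p|+|U|+|q_1|)$, which gives (R2).

Suppose that (R3) fails, so that $\pi$ leans on an arc of $\Pi$ longer than $K^2\nu(\Pi)$. Choose the strip with the fewest cells. Then no cell of the strip violates (R3) along its sides. Attaching along either side a cell with the same $\nu$ and a very long contour gives a regular map. By Lemma 2(b) both sides are straight, so their lengths and $|\partial\pi|$ agree up to a factor $C$. By Lemma 3, the middle part of the strip is $\omega$-thin, where
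$$\omega=C(K^2\nu(\pi)+\nu(\Pi)),\qquad |\partial\pi|\ge K^2\omega/C .$$
Let $\pi_1$ be the one of the two cells with the greater $\nu$, let $\lambda$ be its copy, and let $\pi_2$ be the other cell. Take an $\omega$-thin substrip whose side $q$ on $\pi_1$ has length $K\omega$. If $\pi_1$ is an S- or W-cell, take $q$ inside a letter arc or a power of $A$, respectively.

{\it Case 1: $\pi_1$ is an E- or V-cell.} Suppose that $\pi_2$ is a W-cell. Since $\nu(\pi_2)\le\nu(\pi_1)$ and $n$ is large, the words of its tuple are shorter than a $\lambda$-letter. So its side contains $\lambda$-letters of total length at most $C\omega$. The same bound holds if $\pi_2$ is an S-, E- or V-cell of another copy. Lemma 12(a) excludes these cases, and it also excludes an S-cell of $\lambda$. By Lemma 12(b), both cells belong to the same graph, and the ends of the substrip can be replaced by paths in this graph of total length less than $|q|$. Merge the two closed paths (or split the path, if $\pi_1=\pi_2$), omitting the two sides. This saves at least $g_1\ell^2$ or $g_2\ell^2$, according to the type. By (\ref{quad}) and Lemma 11, the diagrams for the replacements and for the omitted loop cost at most $K^8\nu(\pi_1)^2$, which is less. This contradicts minimality.

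{\it Case 2: $\pi_1$ is an S-cell.} By Lemmas 10 and 3, half of $q$ lies on $\partial\pi_2$. This contradicts (\ref{share}).

{\it Case 3: $\pi_1$ is a W-cell.} The path $q$ contains more than two periods, so $\pi_2$ is a W-cell by Lemma 13. Apply Lemma 8 to the whole middle part of the strip. Its side on $\pi$ contains $100$ blocks because $M\gg1/\eta$. Both numbers $s$ are at least $|\partial\pi|/C\ge K\omega$. We conclude that $\pi$ and $\Pi$ are distinct cells which are mirror images of each other. Their corresponding vertices are joined by a path whose label costs at most $CK\omega^2$. Cancelling them lowers the cost, a contradiction.

Thus $\Delta$ is regular. For S-, E- and V-cells, property $(*)$ is now a special case of Lemma 13. Let a W-cell $\pi$ lean on $q$, where $|q|>(1+\tau/5)|Z|$. The strip is $CK^2\nu(\pi)$-thin away from its ends. In the thin part take two subpaths of $q$ of length $\tau|q|/10$ which differ by one period, and glue the corresponding substrips along them. Since $M$ is large, the resulting sides contain $100$ blocks. By Lemma 8, some vertex of $\pi$ is joined to two points of $q$, one period apart, by paths of length at most $CK^2\nu(\pi)$ whose labels are $\approx$ to each other. Since $q$ is straight, $|Z|\le CK^2\nu(\pi)$, and hence $Z\approx1$. This contradicts tautness. \edvo

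\medskip
{\bf Proof of Theorem 1.} By Proposition 1, (\ref{quad}) holds for all $E_0$. So $\approx$ is equality in $T$, and Lemma 7 holds in $T$ without restrictions. Every relator costs more than $32\kappa$, so (\ref{quad}) shows that $[a,b]\ne1$ in $T$. By Lemma 7, the tuple $(a,b,1,1,a^Nb^N)$ is conjugate to a normal tuple, and hence to a copy. It therefore satisfies $P$. So $G$ maps onto the non-abelian subgroup $\langle a,b\rangle$ of $T$. The other assertions were proved at the end of 2.2. \edvo

\medskip
{\bf Proof of Corollary 1.} Consider the variety defined by the words of $R$ as laws. Since $R$ is fully invariant, its free group of rank two is $G$. Every two-generator group of the variety is perfect modulo its center, so the solvable groups of the variety are abelian. A minimal non-abelian finite group is solvable \cite{mm}, so its finite groups are abelian too. Hence the non-abelian group $G$ is not residually finite. In particular, it is neither free nor virtually nilpotent. \edvo

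\medskip
{\bf Remark.} The theorem concerns rank two, and the variety has infinite exponent. The proof says nothing about finite presentability of its free groups of higher rank, or of infinite relatively free groups of finite exponent.

\end{document}
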